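# Fictitious play in supermodular games: generic convergence and counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether fictitious play converges in games with strategic complementarities has been open since the early 1990s. We show that it does for generic games, but not for all nondegenerate ones. In an open, dense, full-measure set of finite supermodular games, every fictitious play path settles on a strict Nash equilibrium after finitely many rounds. There is no restriction on the numbers of players, actions or equilibria. We obtain analogous results for continuous action spaces, vanishingly smooth fictitious play and multiplicative weights. In the other direction, we give a nondegenerate, strictly supermodular 4×4 game in which fictitious play never meets a tie and never approaches equilibrium. We also construct an open set of two-player supermodular games with Shapley polygons, and prove that such cycles are reached only from a null set of initial beliefs.

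## 1. Introduction

### Previous results

Benaïm and Faure [2] proved that fictitious play with slowly vanishing smoothing is Hannan consistent. Consistency does not say whether players who use the rule learn a Nash equilibrium. Supermodular games include coordination games and many models of oligopoly and network effects. For this class, the question has been open even for ordinary fictitious play (FP). The best results known to me are the following.

- Milgrom and Roberts [15] confined long-run play between the extremal equilibria. This gives convergence when the equilibrium is unique.
- Krishna [13] proved convergence under diminishing returns and a particular tie-breaking rule. For nondegenerate two-player games, Berger [5] removed the tie-breaking rule and allowed ordinal complementarities, still assuming diminishing returns.
- Hahn [9] treated 3×3 games. Berger [4] treated continuous-time FP in nondegenerate 3×m and 4×4 games.
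- Hofbauer and Sandholm [12] and Benaïm and Faure [1] proved convergence of stochastic FP with a *fixed* noise level. Its limits are equilibria of a perturbed game. These proofs use the theory of smooth irreducible cooperative systems [10], which does not apply to exact best replies.

A general proof was claimed in 2008, but Berger [6] showed that it is flawed and that the question remained open. The 2025 survey [7] still describes convergence as a conjecture.

### Setting

There are $N\ge2$ players. The action set $S_p$ of player $p$ is a compact sublattice of a Euclidean space and has at least two points. Put $S=\prod_pS_p$. We write $|a|$ for the $\ell^1$ norm of $a$, and $h(a)$ for the sum of its coordinates. The payoffs $u_p$ are continuous. For $a\le b$ in $S_p$, define the *increment*
$$\varphi_{p,a,b}(y)=u_p(b,y)-u_p(a,y),\qquad y\in S_{-p}.$$

The game is **supermodular** if each $u_p(\cdot,y)$ is supermodular and all increments are nondecreasing in $y$. It is **strictly supermodular** if, in addition, the increments with $a<b$ are strictly increasing. We assume throughout that, for some $L>0$, every $\varphi_{p,a,b}$ is $L|b-a|$-Lipschitz. This is automatic for finite games and for $C^2$ payoffs on a box.

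A finite game is **nondegenerate** if $u_p(a,y)\ne u_p(b,y)$ whenever $a\ne b$ and $y\in S_{-p}$. The positive results use only the weaker property

> **(U)** Each player has a unique best reply to each pure profile.

For finite $S$, let $H$ be the largest number of strict steps in a chain of $S$. For linearly ordered actions, $H=\sum_p(|S_p|-1)$. The supermodular games on a finite $S$ form a polyhedral cone with nonempty interior, which we equip with Lebesgue measure.

Let $X$ be the space of mixed profiles, with the weak topology. Pure profiles are identified with point masses. We write $x\le x'$ if $x'_p$ stochastically dominates $x_p$ for every $p$.

A *prior* is a pair $(b_0,w)$ with $b_0\in X$ and $w>0$. Plays $\pi_1,\pi_2,\dots\in X$ generate the beliefs
$$b_n=\frac{wb_0+\pi_1+\dots+\pi_n}{w+n}. \tag{1}$$
In **fictitious play**, $\pi_{n+1}$ is a profile of pure best replies to $b_n$. Ties may be broken arbitrarily. In *classical* FP, $w=1$ and $b_0$ is an arbitrary pure first move. **Continuous-time FP**, in logarithmic time $\tau$, is the differential inclusion $\dot x\in \mathrm{BR}(x)-x$, where $\mathrm{BR}(x)$ is the set of mixed best-reply profiles.

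For $\theta\in\mathbb R$, the *tilted game*
$$u^\theta_p(a,y)=u_p(a,y)+\theta h(a)$$
is supermodular whenever $u$ is.

### New results

**Theorem 1 (fictitious play).** Fix a supermodular game $u$ and a prior.

(a) For all but countably many $\theta$, every FP path of $u^\theta$ converges, in both actions and beliefs, to a pure Nash equilibrium.

(b) If $S$ is finite, then for all but finitely many $\theta$, every FP path of $u^\theta$ is eventually constant at a strict equilibrium. At most $H$ exceptional values of $\theta$ satisfy (U).

(c) For finite $S$, the games in which every classical FP path is eventually constant at a strict equilibrium form a relatively open, dense, full-measure subset of the supermodular games.

Now let $S$ be finite and fix positive numbers $\beta_n\to\infty$. Define the logit profile $\lambda_n$ by
$$\lambda_{n,p}(a)\propto\exp\big(\beta_nu_p(a,b_{n,-p})\big).$$
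Consider three rules.

1. *Vanishingly smooth FP:* $\pi_{n+1}$ is a pure profile drawn from $\lambda_n$.
2. *Exponential weights:* $\pi_{n+1}=\lambda_n$.
3. *Vanishing payoff shocks*, for linearly ordered actions: player $p$ maximizes $u_p(a,b_{n,-p})+\xi_{n,p}(a)/\beta_n$, where the vectors $\xi_n$ are i.i.d. with a density.

**Theorem 2 (vanishing smoothing).** Fix a prior and one of these rules. In almost every supermodular game, $b_n$ converges almost surely to a strict Nash equilibrium. More precisely, for every supermodular $u$,
$$\sum_{\theta:\ u^\theta\text{ satisfies (U)}}\mathbb P_\theta\big(b_n\text{ does not converge to a strict equilibrium}\big)\le H .$$

With two players, a classical prior and $\beta_n=(n+1)^\nu$, $0<\nu<1$, rule 1 is the consistent strategy of [2]. So this strategy has no regret against any opponent and also learns an exact equilibrium in almost every supermodular game. With two players and $\beta_n=\eta(n+w)$, rule 2 is multiplicative weights with an arbitrary constant step $\eta>0$.

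**Theorem 3 (a fixed game, generic initial beliefs).** Let $u$ be a finite, strictly supermodular game satisfying (U). The initial beliefs from which every continuous-time FP path converges to a strict equilibrium form an open, dense, full-measure subset of $X$.

Genericity cannot be dropped from Theorem 1 or Theorem 3.

**Theorem 4 (counterexamples).**

(a) There is a nondegenerate, strictly supermodular 4×4 game with a classical FP path along which best replies are always unique and no limit point of the beliefs is a Nash equilibrium.

(b) There is a nonempty open set of nondegenerate, strictly supermodular 54×54 games in which continuous-time FP has a periodic orbit containing no Nash equilibrium. Along it, the players use pure actions and switch one at a time, finitely often per period.

Both examples have linearly ordered actions.

The main new step is Lemma 6. If the beliefs of two paths with different tilts are stochastically ordered, then asymptotically their *supports* are ordered. A lattice has room for only a few nontrivial ordered supports. The proof compares one path with time dilations of the other, in the spirit of the sliding method of Berestycki and Nirenberg [3].

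## 2. A separation principle

For $x,x'\in X$, define
$$d(x,x')=\sum_p\sup_f\int f\,d(x_p-x'_p),\qquad \rho(x,x')=\sum_p\iint|(a-b)^+|\,x_p(da)\,x'_p(db),$$
where $f$ ranges over the nondecreasing 1-Lipschitz functions on $S_p$. Let $K$ be the diameter of $S$. We use the following elementary facts.

- $0\le d\le\rho\le K$, since $f(a)-f(b)\le f(a)-f(a\wedge b)\le|(a-b)^+|$.
- $d$ is jointly convex, satisfies the triangle inequality, and vanishes when $x\le x'$.
- $\rho$ is continuous and is affine in each argument. It vanishes exactly when every point of $\operatorname{supp}x$ is at most every point of $\operatorname{supp}x'$.

The total loss from playing $\pi$ against the belief $x$ is
$$\ell^\theta(\pi,x)=\sum_p\Big[\max_a u_p^\theta(a,x_{-p})-u_p^\theta(\pi_p,x_{-p})\Big].$$
It is nonnegative and continuous, and it is affine in $\pi$. From now on we often omit the subscript $-p$.

Our first lemma is a quantitative form of Topkis's comparison argument [18].

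**Lemma 5.** For all $\theta,\theta'$ and all $\pi,\pi',x,x'\in X$,
$$\big(\theta'-\theta-L\,d(x,x')\big)\,\rho(\pi,\pi')\le\ell^\theta(\pi,x)+\ell^{\theta'}(\pi',x').$$

*Proof.* Fix $a,b\in S_p$. Put $\varphi=\varphi_{p,a\wedge b,a}$ and
$$m=|(a-b)^+|=h(a)-h(a\wedge b)=h(a\vee b)-h(b).$$
Supermodularity in the player's own action gives
$$\big[u^\theta_p(a\wedge b,x)-u_p^\theta(a,x)\big]+\big[u_p^{\theta'}(a\vee b,x')-u_p^{\theta'}(b,x')\big]\ge(\theta'-\theta)m+\varphi(x')-\varphi(x). \tag{2}$$
The function $\varphi$ is nondecreasing and $Lm$-Lipschitz. Changing one opponent's distribution at a time gives $\varphi(x)-\varphi(x')\le Lm\,d(x,x')$. The two brackets in (2) are at most the losses of $a$ and $b$. Integrate against $\pi_p\otimes\pi'_p$ and sum over $p$. ∎

A **myopic path** of $u^\theta$ is a measurable map $\pi:(0,\infty)\to X$ whose averages $x(t)=\frac1t\int_0^t\pi(r)\,dr$ satisfy
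$$\frac1t\int_0^t\ell(r)\,dr\longrightarrow0,\qquad\text{where }\ell(r)=\ell^\theta(\pi(r),x(r)).$$

**Lemma 6 (separation).** Let $\pi,\pi'$ be myopic paths of $u^\theta,u^{\theta'}$, where $\theta<\theta'$. If $d(x(t),x'(t))\to0$, then $\rho(x(t),x'(t))\to0$.

*Proof.* For $r\le t$ we have $x(t)=(r/t)x(r)+(1-r/t)y$ for some $y\in X$. By convexity, for all $r,t>0$ in either order,
$$d(x(r),x(t))\le K|\log(t/r)|. \tag{3}$$
Put $\gamma=\theta'-\theta$, and choose $\eta>0$ with $LK\eta\le\gamma/4$. Call $c>0$ *good* if $d(x(ct),x'(t))\to0$. By hypothesis, $1$ is good.

Suppose that $c_0$ is good and $|\log(c/c_0)|\le\eta$. By (3), $L\,d(x(ct),x'(t))\le\gamma/2$ for large $t$. For these $t$, Lemma 5 gives
$$\rho(\pi(ct),\pi'(t))\le\frac2\gamma\big(\ell(ct)+\ell'(t)\big).$$
Both paths are myopic, so
$$A_c(t):=\frac1t\int_0^t\rho(\pi(cr),\pi'(r))\,dr\longrightarrow0. \tag{4}$$
Since $x(ct)=\frac1t\int_0^t\pi(cr)\,dr$, convexity gives $d(x(ct),x'(t))\le A_c(t)$. Hence $c$ is good.

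The step $\eta$ does not depend on $c_0$. Therefore every $c>0$ is good and satisfies (4). Finally,
$$\rho(x(t),x'(t))=\frac1{t^2}\int_0^t\!\!\int_0^t\rho(\pi(r),\pi'(r'))\,dr\,dr'\le\int_0^1\big[A_c(t)+A_{1/c}(ct)\big]\,dc.$$
Here we substituted $r=cr'$ on $\{r\le r'\}$ and $r'=cr$ on $\{r'\le r\}$. The right side tends to zero by dominated convergence. ∎

**Lemma 7.** Let $\pi$ be a myopic path of $u^\theta$. Suppose that $x(t_n)\to g\in S$ for some sequence $t_n\to\infty$.

(a) The profile $g$ is a Nash equilibrium of $u^\theta$.

(b) If $g^-\le g$ is a pure equilibrium of $u^{\theta^-}$ with $\theta^-<\theta$, then $\rho(g^-,x(t))\to0$. Symmetrically, if $g^+\ge g$ is a pure equilibrium of $u^{\theta^+}$ with $\theta^+>\theta$, then $\rho(x(t),g^+)\to0$.

*Proof.* (a) Fix $c\in(0,1)$. For $r\in[ct_n,t_n]$, the measure $x_p(r)$ is setwise at most $x_p(t_n)/c$. So $x(r)\to g$ uniformly on these intervals, and
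$$\ell^\theta(x(t_n),g)=\frac1{t_n}\int_0^{t_n}\ell^\theta(\pi(r),g)\,dr\le c\max\ell^\theta+o(1).$$
Letting $n\to\infty$ and then $c\to0$ gives $\ell^\theta(g,g)=0$.

(b) Put $\gamma=\theta-\theta^-$ and $\psi(t)=\rho(g^-,x(t))$. Then $\psi(t_n)\to0$ and $t\psi(t)=\int_0^t\rho(g^-,\pi(r))\,dr$. Whenever $L\psi(r)\le\gamma/2$, Lemma 5 gives $\rho(g^-,\pi(r))\le2\ell(r)/\gamma$. Hence, as long as $L\psi\le\gamma/2$ on $[t_n,t]$,
$$\psi(t)\le\eta_n:=\psi(t_n)+\frac2\gamma\sup_{T\ge t_n}\frac1T\int_0^T\ell(r)\,dr.$$
We have $\eta_n\to0$. Once $L\eta_n<\gamma/2$, continuity shows that the bound holds for all $t\ge t_n$. Thus $\psi(t)\to0$. ∎

We will use the following counting fact twice.

> **(C)** Let $S$ be finite and let $B^0,\dots,B^H\subset S$ be nonempty. If every element of $B^k$ is at most every element of $B^{k+1}$ for each $k$, then some $B^k$ is a singleton.

Otherwise the chain $\inf B^0<\sup B^0\le\inf B^1<\cdots<\sup B^H$ would have at least $H+1$ strict steps.

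**Proposition 8.** For each $\theta\in\Theta\subset\mathbb R$, let $\pi^\theta$ be a myopic path of $u^\theta$. Assume that $x^\theta(t)\le x^{\theta'}(t)$ for all $t$ whenever $\theta<\theta'$.

(a) If $\Theta=\mathbb R$, there is a countable set $C$ such that, for $\theta\notin C$, $x^\theta(t)$ converges to a pure equilibrium $g(\theta)$. The map $g$ is nondecreasing and continuous on $\mathbb R\setminus C$.

(b) If $S$ is finite and (U) holds throughout $\Theta$, then at most $H$ of the $x^\theta$ fail to converge to a strict equilibrium.

*Proof.* (a) Choose $t_n\to\infty$ such that $x^q(t_n)$ converges to some $\xi^q$ for every rational $q$. By Lemma 6, the supports of the $\xi^q$ are ordered. Define, coordinatewise,
$$g_-(\theta)=\sup\bigcup_{q<\theta}\operatorname{supp}\xi^q,\qquad g_+(\theta)=\inf\bigcup_{q>\theta}\operatorname{supp}\xi^q.$$
For $\theta<\theta'$ we have $g_-(\theta)\le g_+(\theta)\le g_-(\theta')$. The open intervals $(h(g_-(\theta)),h(g_+(\theta)))$ are therefore disjoint. So $g_-=g_+=:g$ outside a countable set $C$. Since $g_-$ is left-continuous and $g_+$ is right-continuous, $g$ is continuous on $\mathbb R\setminus C$.

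Let $\theta\notin C$. By Lemma 6, every limit point of $x^\theta(t_n)$ is supported in the order interval $[g_-(\theta),g_+(\theta)]$. Hence $x^\theta(t_n)\to g(\theta)$, which is an equilibrium by Lemma 7(a).

Now take $\theta^-<\theta<\theta^+$ outside $C$. By Lemma 7(b), every limit point of $x^\theta(t)$ as $t\to\infty$ is supported in $[g(\theta^-),g(\theta^+)]$. Letting $\theta^\pm\to\theta$ proves convergence.

(b) Take any $H+1$ parameters and a sequence of times along which all their averages converge. By Lemma 6 and (C), one of the limits is a pure profile $g$. By Lemma 7(a) and (U), it is a strict equilibrium of its game. It remains an equilibrium for all nearby tilts. Lemma 7(b) with $g^\pm=g$ shows that the corresponding path converges to $g$. ∎

## 3. Proofs of Theorems 1 and 2

Embed a discrete process in continuous time by setting $\pi(t)=\pi_{\lceil t\rceil}$. By (1), $x(t)$ and $b_{\lceil t\rceil-1}$ differ by $O(1/t)$ in total variation. The path is therefore myopic whenever the losses $\ell^\theta(\pi_{n+1},b_n)$ have Cesàro limit zero.

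In a finite game, (U) fails for only finitely many tilts. Indeed, the best replies to a pure profile form a sublattice. A failure of (U) therefore gives a tie between two actions $a<b$, and each such tie determines $\theta$.

**Proof of Theorem 1.** FP has zero losses, so its paths are myopic. Consider any two FP paths with the same prior and tilts $\theta<\theta'$. If $b_n\le b'_n$, Lemma 5 gives $\pi_{n+1}\le\pi'_{n+1}$, and hence $b_{n+1}\le b'_{n+1}$. By induction, the paths are ordered, however ties are broken.

(a) For each $\theta$, select a path violating the conclusion if one exists, and any path otherwise. By Proposition 8(a), $b_n^\theta\to g(\theta)$ for $\theta\notin C$. Take $\theta^-<\theta<\theta^+$ outside $C$. Both $d(g(\theta^-),b_n^\theta)$ and $d(b_n^\theta,g(\theta^+))$ tend to zero. Lemma 5 then gives
$$g(\theta^-)\le\pi^\theta_{n+1}\le g(\theta^+)$$
for large $n$. By continuity of $g$, the actions also converge to $g(\theta)$. Thus no violating path exists for $\theta\notin C$.

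(b) Select violating paths in the same way and apply Proposition 8(b). If beliefs converge to a strict equilibrium, that equilibrium is eventually the unique best reply.

(c) Call a game *bad* if some classical FP path violates the conclusion. There are finitely many classical priors, so by (b) every line $\{u^\theta\}$ contains finitely many bad games.

The bad set is also closed. Suppose that bad games $u^{(j)}$ converge to a game $u$ that is not bad. Along a subsequence, their violating paths stabilize round by round to a classical FP path of $u$. That path settles on a strict equilibrium $g$. For small $\eta$, the profile $g$ is the unique best reply throughout
$$W=\{x:\ x_p(g_p)>1-\eta\text{ for all }p\} \tag{5}$$
in every game near $u$. A path whose beliefs enter $W$ therefore stays there and plays $g$ forever. The limiting path enters $W$, so the violating paths do too for large $j$. This is a contradiction.

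By Fubini's theorem the bad set is null, and so its complement is dense. ∎

**Proof of Theorem 2.** Under rules 1 and 2, the conditional expected loss at $b_n$ is at most $\sum_p\log|S_p|/\beta_n$. Under rule 3, the loss is at most a constant times $\min(1,\|\xi_n\|/\beta_n)$, whose expectation tends to zero. Losses are bounded, so the strong law for bounded martingale differences shows that the paths are almost surely myopic.

Fix $\theta_1<\dots<\theta_k$ satisfying (U). We couple the $k$ processes so that their plays are ordered. Suppose inductively that their beliefs at time $n$ are ordered.

For rules 1 and 2 we use Holley's inequality [11]. It states that positive probability vectors on a finite distributive lattice satisfy $\mu\le\mu'$ whenever
$$\mu(a\wedge b)\,\mu'(a\vee b)\ge\mu(a)\,\mu'(b)\quad\text{for all }a,b.$$
For the logit distributions, this hypothesis follows by multiplying (2) by $\beta_n$ and exponentiating. This settles rule 2.

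For rule 1, stochastically ordered distributions admit an ordered coupling, by Strassen's theorem [17]. Glue these couplings along $\theta_1,\dots,\theta_k$, independently for each player.

For rule 3, use the same shocks in all $k$ games. With linearly ordered actions, adding a function of the player's own action preserves supermodularity. Lemma 5, applied to the shocked game, orders the choices.

By Proposition 8(b), almost surely at most $H$ of the coupled processes fail. Taking expectations, and then the supremum over finite sets of tilts, proves the displayed inequality.

The failure probability is a Borel function of the payoffs. On every line $\{u^\theta\}$ it vanishes outside a countable set. Fubini's theorem completes the proof. ∎

**Remark.** With three or more players, one may instead use the *joint* empirical distribution as the belief. Theorems 1 and 2 hold in that model with the same proofs. Take $X$ to be the probability measures on $S$, and define $d$ using nondecreasing 1-Lipschitz functions on $S$.

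## 4. Proof of Theorem 3

Here the game is fixed, so the strict inequality needed for sliding must come from the dynamics.

Let $\mathcal O$ be the open set of pairs $(x,x')$ such that $\varphi_{p,a,b}(x)<\varphi_{p,a,b}(x')$ for all $p$ and all $a<b$. It has two properties.

- **(O1)** If $(x,x')\in\mathcal O$, every pure best reply to $x$ is at most every pure best reply to $x'$. This follows from (2) with $\theta=\theta'$.
- **(O2)** If $x\le x'$ and $x_q\ne x_q'$ for at least two players $q$, then $(x,x')\in\mathcal O$. Indeed, each player has an opponent whose distribution strictly increases.

Write $x\ll x'$ if $x_p(E)<x'_p(E)$ for every $p$ and every nonempty proper upper set $E\subset S_p$.

**Claim.** If solutions $x^0,\dots,x^H$ satisfy $x^0(0)\ll\dots\ll x^H(0)$, then one of them converges to a strict equilibrium.

Suppose that none does.

**Step 1: small shifts.** Let $x,x'$ be any solutions with $x(0)\ll x'(0)$. As long as $x(\tau)\ll x'(\tau)$, their best replies are ordered, so
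$$e^\tau\big[x'_p(\tau)(E)-x_p(\tau)(E)\big]$$
is nondecreasing for every upper set $E$. Hence the relation $\ll$ persists forever.

Apply this also to small forward time shifts of the solutions. We obtain $s_0>0$ such that, for every $k<H$,
$$x^k(\tau)\ll x^{k+1}(\tau')\qquad\text{whenever }\tau,\tau'\ge0\text{ and }|\tau-\tau'|\le s_0. \tag{6}$$

**Step 2: a recurrent limit.** Consider the locally uniform limits of $(x^0,\dots,x^H)(\tau_n+\cdot)$ as $\tau_n\to\infty$. Solutions are uniformly Lipschitz, so these limits form a nonempty compact set invariant under time shifts. They are tuples of solutions on all of $\mathbb R$, because BR has a closed graph and convex values.

Choose a minimal nonempty compact invariant subset $\mathcal M$, and a point $(z^0,\dots,z^H)\in\mathcal M$. By minimality, every forward orbit and every backward orbit is dense in $\mathcal M$.

Call player $q$ *active* in $z^k$ if $z^k_q$ is not a constant pure action. Each $z^k$ has at least two active players. To see this, note that a solution of $\dot z=\pi-z$ on $\mathbb R$ satisfies
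$$z(\tau)=\int_0^\infty e^{-r}\pi(\tau-r)\,dr. \tag{7}$$
If all but one player were inactive, (U) and (7) would make the last player inactive too. Then $z^k$ would be a strict equilibrium and a limit point of $x^k$. The solution $x^k$ would enter the neighbourhood (5) and converge, contrary to assumption.

**Step 3: sliding.** Fix $k<H$ and write $z=z^k$, $z'=z^{k+1}$. Let $J$ be the set of $s\in\mathbb R$ for which
$$\tau\longmapsto e^\tau\big[z'_q(\tau)(E)-z_q(\tau+s)(E)\big] \tag{8}$$
is nondecreasing for every $q$ and every upper set $E$. The set $J$ is closed, and it contains $[-s_0,s_0]$ by (6). Let $I$ be its connected component containing $0$. We show that $I$ is open.

Take $s\in I$. By density of the orbit, the functions (8) are nondecreasing for every tuple in $\mathcal M$. They tend to zero at $-\infty$, so $z(\tau+s)\le z'(\tau)$ throughout $\mathcal M$.

Let $q$ be active in $z$. Suppose that $z_q(\tau+s)=z'_q(\tau)$ for some tuple in $\mathcal M$ and some time $\tau$. By monotonicity of (8), equality holds for that tuple at all earlier times. By density of its backward orbit, equality holds throughout $\mathcal M$. For our chosen tuple, it follows that
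$$z_q(\tau+s')\le z_q(\tau+s)\qquad(\tau\in\mathbb R,\ s'\in I).$$
Since $I$ is a nondegenerate interval containing $s$, the function $z_q$ is monotone in time. By recurrence it is constant. Thus $z_q\equiv z'_q\equiv\mu$, and $\mu$ is not pure because $q$ is active.

Choose an upper set $E$ with $0<\mu(E)<1$. There are time intervals of length $s_0$ on which both $x^k_q(E)$ and $x^{k+1}_q(E)$ are arbitrarily close to $\mu(E)$. On such an interval, $x_q^k$ must use a best reply in $E$, since otherwise its mass on $E$ would shrink by the factor $e^{-s_0}$. Likewise, $x_q^{k+1}$ must use a best reply outside $E$. This contradicts (6) and (O1).

Equality therefore never occurs for the two active players. By (O2), the pairs $(z(\tau+s),z'(\tau))$, taken over all of $\mathcal M$, form a compact subset of $\mathcal O$. Since $z$ is Lipschitz,
$$(z(\tau+s'),z'(\tau))\in\mathcal O$$
for all $\tau$ and all $s'$ sufficiently close to $s$. By (O1), these $s'$ belong to $J$. So $I$ is open and closed, and $I=\mathbb R$.

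**Step 4: counting.** We have shown that $(z^k(\tau),z^{k+1}(\tau'))\in\mathcal O$ for all $\tau,\tau'$. Let $B^k$ be the set of all pure best-reply profiles along $z^k$. These sets are ordered by (O1). By (7) and Step 2, none is a singleton. This contradicts (C) and proves the Claim.

To finish, let $Z\subset X$ be the set of initial beliefs admitting a solution that does not converge to a strict equilibrium. It is closed. Indeed, such solutions have locally uniformly convergent subsequences, and if the limit entered a neighbourhood (5), so would the approximating solutions.

Let $v_p=\delta_{\max S_p}-\delta_{\min S_p}$. Then $v_p(E)=1$ for every nonempty proper upper set $E$. Distinct points of $X$ on a line with direction $v$ are therefore ordered by $\ll$. By the Claim, each such line meets $Z$ in at most $H$ points. Fubini's theorem shows that $Z$ is null. ∎

## 5. Proof of Theorem 4

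### (a) A 4×4 game

Let $\alpha=1/\sqrt2$. Each player has actions $0,1,2,3$. A player choosing $i$ against $j$ receives $M_{ij}$, where
$$M=\begin{pmatrix}0&0&0&0\\ \alpha&-2&-8&-9\\ 3\alpha&-3&-18&-36\\ 16\alpha&-64&-80&-160\end{pmatrix}.$$
Each column has distinct entries, so the game is nondegenerate. The differences of consecutive rows are
$$(\alpha,-2,-8,-9),\qquad(2\alpha,-1,-10,-27),\qquad(13\alpha,-61,-62,-124).$$
All three are strictly decreasing. Give player 1 the usual order and player 2 the reverse order. The game is then strictly supermodular.

Let both players start with action $0$. As long as best replies are unique, they have the same vector of action counts $c=(c_0,\tilde c)$, where $\tilde c=(c_1,c_2,c_3)$. Put
$$R=\begin{pmatrix}0&-2&1\\1&0&-2\\-2&1&0\end{pmatrix},\qquad z_k(c)=(R\tilde c)_k+\alpha c_0-2c_1-6c_2-10c_3\quad(k=1,2,3).$$
Then $Mc=(0,z_1,3z_2,16z_3)$. Since $c_0\ge1$, the $z_k$ are irrational, and their differences are integers.

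Let $z^*=\max_k z_k$. Initially $z^*=\alpha$. We show inductively that best replies are unique and $-12<z^*\le\alpha$.

- If $z^*<0$, the unique best reply is $0$. Playing it raises every $z_k$ by $\alpha$.
- If $0<z^*\le\alpha<1$, only the maximal $z_k$ are positive. The weights $1,3,16$ are distinct, so the best reply is unique, and it maximizes $(R\tilde c)_k$. Playing it lowers every $z_k$ by an amount between $1$ and $12$.

This completes the induction. Moreover, $\tilde c$ changes only in a coordinate that maximizes $R\tilde c$, and $R$ has zero diagonal. Hence $\max_k(R\tilde c)_k$ never decreases from its initial value $0$. This last observation is a familiar one for rock–paper–scissors; compare [8, 16].

Every limit point of the beliefs thus has the form $(x,x)$, with
$$\max_kz_k(x)=0,\qquad\max_k(R\tilde x)_k\ge0.$$
The first relation excludes $\tilde x=0$.

Suppose that $(x,x)$ is an equilibrium. Every $k$ in the support of $\tilde x$ then has $z_k(x)=0$, and so maximizes $(R\tilde x)_k$. Therefore
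$$0\le\tilde x^{\mathsf T}R\tilde x=-(x_1x_2+x_2x_3+x_3x_1).$$
It follows that $\tilde x$ is supported on a single action $k$. But then $(R\tilde x)_k=0$, while another coordinate of $R\tilde x$ is positive. This is a contradiction. ∎

### (b) A robust Shapley polygon

In this construction the players take turns to "work", alternating quickly between high and low actions. The alternation almost cancels the complementarity felt by the other player, who stays idle.

**The game.** The actions are $0,\dots,53$. Actions $0$ and $53$ are *idle* and have type $\sigma=0$. The others are *working* actions, with types
$$\sigma(k)=(-1)^{k+1}\quad(1\le k\le26),\qquad\sigma(k)=2(-1)^{k+1}\quad(27\le k\le52).$$
Order the actions by type, with $0$ before $53$ and other ties resolved in any fixed way. Let $\operatorname{rk}(k)$ be the rank of $k$ in this order.

On the opponent's count vector $Y\in\mathbb R^{54}$, define the linear forms
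$$t=\sum_kY_k,\qquad r=\frac83\sum_{k=1}^{52}Y_k,\qquad D=\sum_{k=1}^{26}Y_k-\sum_{k=27}^{52}Y_k,\qquad G=\sum_k\sigma(k)Y_k.$$
For small $\varepsilon>0$, set
$$\begin{aligned}
V_0&=r-t+5D,\qquad V_1=0,\\
V_{k+1}&=V_k+\varepsilon\big(t-(1+k/52)r\big)\qquad(1\le k\le51),\\
V_{53}&=V_{52}+t-2r+5D.
\end{aligned}$$
Put $\kappa_0=-5$ and $\kappa_{53}=5$, and put $\kappa_k=16\operatorname{sign}\sigma(k)$ for working $k$. For $\omega\ge1$ close to $1$, define
$$U_k=V_k+\omega\big(\kappa_k+\sqrt\varepsilon\,\operatorname{rk}(k)\big)G.$$
Each player's payoff for $k$ against $j$ is $U_k(\delta_j)$, where $\delta_j$ is the $j$th unit vector.

**Supermodularity.** Payoffs depend on $j$ only through $\sigma(j)$. At $\varepsilon=0$, $V_k$ vanishes for working $k$, and the remaining values are:

| $\sigma(j)$ | $0$ | $\pm1$ | $\pm2$ |
|---|---|---|---|
| $V_0(\delta_j)$ | $-1$ | $20/3$ | $-10/3$ |
| $V_{53}(\delta_j)$ | $1$ | $2/3$ | $-28/3$ |

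Let $k'$ immediately follow $k$ in the order, and increase $\sigma(j)$ by one.

- If exactly one of $k,k'$ is idle, $V_{k'}-V_k$ changes by at most $10+O(\varepsilon)$, while $\kappa_{k'}-\kappa_k=11$.
- If both are idle, the change is at most $8+O(\varepsilon)$, while $\kappa_{k'}-\kappa_k=10$.
- If neither is idle, the change is $O(\varepsilon)$, while the rank term contributes at least $\sqrt\varepsilon$.

In every case $U_{k'}-U_k$ increases when $\varepsilon$ is small. So the game is supermodular.

**The cycle.** Use real time $t=e^\tau$ and counts $t\,x$. In these variables, the count of the action being played grows at unit rate.

For $j\in\mathbb Z$, let player 1 work during $9^j[1,2]$ and player 2 during $9^j[3,6]$. During a working interval, a player uses actions $1,\dots,52$ in turn, for equal times. At all other times the player is idle. The forms $t,r,D,G$ do not depend on which idle action is used.

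By homogeneity and the symmetry between the players, it suffices to check player 1's best replies for $t\in[2/3,6]$.

On $[2/3,3]$, player 2 is idle, $D=G=0$, and $r=\frac83\left(\frac13+\frac1{27}+\cdots\right)=1$. For every $0\le k\le52$, the difference $U_{k+1}-U_k$ is a positive multiple of $t-(1+k/52)$. Player 1 therefore uses $0$ until time $1$, works as prescribed, and uses $53$ after time $2$.

On $[3,6]$, write $t=3+s$ and $\gamma=3/52$. Then $r=1+8s/3$ and $D=\min(s,3-s)$. The function $G$ is a sequence of tents with base $2\gamma$. Their height is $\gamma$ for $s\le3/2$ and $2\gamma$ for $s\ge3/2$.

First evaluate payoffs at $(\varepsilon,\omega)=(0,1)$. Working actions earn at most $16G$. Since $11\gamma<1$ and $42\gamma<3$,
$$U_{53}=1+\tfrac23s+5G>16G\quad(s\le\tfrac32),\qquad U_0=13-\tfrac{10}3s-5G>16G\quad(s\ge\tfrac32).$$
So player 1 stays idle. The choice of idle action is governed by
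$$U_{53}-U_0=3-6s+10G.$$
This is negative for $s\ge3/2$. For $s\le 3/2$ it is piecewise linear, with values $(52-12i)\gamma$ at $s=2i\gamma$ and $(56-12i)\gamma$ at $s=(2i+1)\gamma$. It has exactly one zero, which lies in $(9\gamma,10\gamma)$ and is crossed with nonzero slope. These conclusions on $[3,6]$ persist for $(\varepsilon,\omega)$ near $(0,1)$.

We have obtained an FP path whose pair of count vectors satisfies $Z(9t)=9Z(t)$. At each switch, exactly one player has two best replies, and their payoff difference crosses zero transversally. At all other times best replies are unique.

**Robustness.** We use a linear return map, as in Krishna and Sjöström [14]. Work in the vector space of pairs of count vectors with equal totals. A phase with velocity $v$ ends when a linear payoff difference $f$ vanishes, where $f(v)\ne0$. It defines the linear map
$$Z\longmapsto Z-\frac{f(Z)}{f(v)}\,v.$$
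Let $\Pi$ be the composition of these maps over the phases in $[2/3,6]$. Then $Z(2/3)$ is an eigenvector with eigenvalue $9$. We show that $\omega$ can be chosen so that this eigenvalue is algebraically simple.

Let $\zeta_p=(r,D,G)$, evaluated on player $p$'s counts. While player 1 works, $\zeta_2$ is constant. Her switching times solve $U_{k+1}=U_k$ and are linear in $\zeta_2$. Her work therefore adds $\Lambda\zeta_2$ to $\zeta_1$, for a 3×3 matrix $\Lambda$. Its columns are found as follows.

- The input $(1,0,0)$ gives every working action duration $1/52$.
- The input $(0,1,0)$ gives actions $1$ and $52$ formal duration $-5$, and all other working actions duration $0$.
- The input $(0,0,1)$ gives durations proportional to $\omega$.

Hence, for constants $A,B,C$ depending only on $\varepsilon$,
$$\Lambda=\begin{pmatrix}8/3&-80/3&A\omega\\0&0&B\omega\\0&5&C\omega\end{pmatrix}.$$
One eigenvalue is $8/3$. The other two are the roots of $a^2-C\omega a-5B\omega$. After excluding at most two values of $\omega$, neither root equals $\pm8/3$. Fix such an $\omega$.

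Player 2 then performs the same update. So $\Pi$ induces on $(\zeta_1,\zeta_2)$ the matrix
$$\begin{pmatrix}I&\Lambda\\\Lambda&I+\Lambda^2\end{pmatrix}.$$
Its characteristic polynomial is $\prod_a\big((\mu-1)^2-\mu a^2\big)$, where $a$ runs over the eigenvalues of $\Lambda$. The factor for $a=8/3$ is $(\mu-9)(\mu-1/9)$, and the other two factors do not vanish at $9$.

On the subspace $\zeta_1=\zeta_2=0$, the first phase map projects onto $\{t=0\}$ along idle actions. All payoffs vanish there, so the later phase maps do nothing. Thus $\Pi$ has only the eigenvalues $0$ and $1$ on this subspace. The eigenvalue $9$ is therefore simple.

Now perturb both payoff matrices slightly and arbitrarily. The return map for the same sequence of phases varies continuously. It has a real eigenvalue $\mu$ near $9$, with a positive eigenvector $Z$ near $Z(2/3)$. This vector lies on the final switching hyperplane, because it is in the image of the return map.

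Starting from $Z$, all phase durations remain positive. At the phase endpoints, the prescribed ties hold by construction, and all other best-reply inequalities remain strict by continuity. By linearity, the prescribed actions are the unique best replies inside each phase. We obtain an FP path from $Z$ to $\mu Z$, which extends by homogeneity.

Its beliefs are periodic in $\tau$. They have full support, while each player has at most two best replies, so none of them is an equilibrium.

Thus every game in a neighbourhood of our supermodular game has the required orbit. That neighbourhood contains a nonempty open set of nondegenerate, strictly supermodular games. ∎

## 6. Scope

The exceptional sets in Theorems 1(a), 1(b) and 2 may depend on the prior, and we give no convergence rates. The positive results use cardinal supermodularity, while the counterexamples also refute the conjecture for ordinal complementarities. It remains open whether vanishingly smooth FP converges almost surely in *every* nondegenerate, strictly supermodular game.
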